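\documentclass[11pt]{amsart}

\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Aut}{Aut}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
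\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[YTD fails on an open set of polarizations]{The Yau-Tian-Donaldson conjecture \\ fails on an open set of polarizations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a smooth projective variety and a non-empty open subset of its Kähler cone in which every polarization is K-stable and no class contains an extremal Kähler metric.
The Yau-Tian-Donaldson conjecture thus cannot be saved by assuming the polarization to be general, nor by requiring K-stability of all nearby polarizations.
The variety is a Calabi-Yau fibration, one ingredient of which is a K-unstable cohomogeneity one Fano manifold of Picard rank one.
\end{abstract}

\maketitle

\section{Introduction}

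A polarized manifold \((X,L)\) is called K-stable if all its non-trivial normal ample test configurations have positive Donaldson-Futaki invariant.
The Yau-Tian-Donaldson conjecture, in the form given by Donaldson \cite{Don02}, predicts that \(c_1(L)\) then contains a constant scalar curvature Kähler (cscK) metric.
Delcroix \cite{Del20} proved the conjecture for all polarizations of cohomogeneity one manifolds, and the examples there show how it can be used to determine which part of the Kähler cone consists of cscK classes.
We refer to \cite{Del25} for a survey of this point of view.

The general picture has changed recently.
Strengthened versions of the conjecture are now theorems \cite{BJ25,DZ25,Tru26}, and in particular uniform K-stability implies the existence of a cscK metric \cite{Tru26}.
On the other hand, Liu \cite{Liu26} gave a K-polystable fivefold without cscK metric, following a mechanism found by Apostolov, Calderbank, Gauduchon and Tønnesen-Friedman \cite{ACGT08}.
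Tian and Zhang \cite{TZ26} studied this example further, and report on an unverified K-stable candidate.
In the examples of \cite{ACGT08,Liu26}, the Kähler class is tuned so that a certain polynomial has an irrational double root.
Since K-semistability is a closed condition on the class \cite{SD18} while uniform K-stability is an open one \cite{BJ23,Tru26}, one may hope that such accidents only happen along the wall between stable and unstable classes.
The original conjecture would then still hold for a general polarization, and still describe the cscK classes up to a nowhere dense set.
We show that this is not the case.

\begin{thm}
\label{thm_YTD}
There exist a smooth projective variety \(X\), with \(H^2(X,\bbR)\) spanned by divisor classes, and a non-empty open subcone \(U\) of its Kähler cone, such that
\begin{enumerate}
\item \((X,L)\) is K-stable for every line bundle \(L\) with \(c_1(L)\in U\);
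\item no class in \(U\) contains an extremal Kähler metric.
\end{enumerate}
\end{thm}

No equivariance is assumed on test configurations.
The variety has Picard rank eight and very large dimension, which we have not tried to reduce.
The obstruction is again an irrational crease, so the theorem says nothing against the variants of the conjecture which allow real polarizations on test configurations, as suggested in \cite{TZ26}.

The new point is to make the irrational crease independent of the Kähler class.
Our variety is a Calabi-Yau fibration over \(\bbP^1\times\bbP^b\), and we use adiabatic classes, for which stability is governed to first order by the base (compare \cite{Hat22}).
We arrange that the first order term vanishes on a two-dimensional cone of valuations, whatever the class.
On the test configurations built from this cone, the class then only enters the non-Archimedean Mabuchi functional through a positive factor, and a single numerical coincidence serves for all classes.
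Asking for the total space to be smooth makes the first order term positive.
We compensate with a K-unstable Fano manifold of Picard rank one, whose instability cannot depend on the polarization.

The paper is organized as follows.
Section~\ref{sec_recollections} gathers facts on K-stability, on this Fano manifold, and two elementary estimates.
We construct \(X\) in Section~\ref{sec_construction} and prove Theorem~\ref{thm_YTD} in Section~\ref{sec_proof}.
The example in convex geometry which provides the irrational crease is worked out in Section~\ref{sec_example}.

\section{Recollections}
\label{sec_recollections}

\subsection{Test configurations and filtrations}

By a valuation on a variety we mean a non-negative rational multiple of a divisorial valuation, the trivial one included.
We write \(A(v)\) for the log discrepancy, and evaluate \(v\) on sections of line bundles by trivializing at its center.
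A filtration of a finite dimensional vector space is viewed as a function \(\cF\), invariant under non-zero scalars, with \(\cF(s+s')\geq\min(\cF(s),\cF(s'))\).
Its \emph{total weight} and its \emph{mean} are the sum and the average of its values on an orthogonal basis.
Total weights are additive in exact sequences, and any two filtrations have a common orthogonal basis.
For filtrations of the spaces \(H^0(X,\ell L)\), we let \(\cE(\cF)\) be the limit of the means divided by \(\ell\).
Throughout, \(\ell\) is large and divisible.

The following facts can be found in \cite{BHJ17}.
Let \((\cX,\cL)\) be a normal ample test configuration for a polarized \(n\)-fold \((X,L)\), compactified over \(\bbP^1\).
Choose a smooth equivariant model dominating both \(\cX\) and \(X\times\bbP^1\), with central fiber \(\sum b_iE_i\).
Each \(E_i\) induces a valuation \(v_i\) on \(X\), exactly one of which is trivial, and any given valuation occurs on a suitable model.
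Omitting pull-backs, we have
\[ \cL=L+\sum b_ic_iE_i, \qquad K^{\log}=K_X+\sum b_iA(v_i)E_i, \]
where \(c_i\in\bbQ\) and \(K^{\log}\) is the relative log canonical class.
Up to rounding, the filtration associated with \(\cL\) on \(H^0(X,\ell L)\) is \(\cF=\min_i(v_i+\ell c_i)\), and \(c_i\) is the smallest constant such that \(\cF\leq v_i+\ell c_i\) for all \(\ell\).
One has \(\cE:=\cE(\cF)=\cL^{n+1}/((n+1)L^n)\).
The non-Archimedean Mabuchi and \(J\)-functionals are
\[ \cM=\frac{K^{\log}\cdot\cL^n}{L^n}-\frac{nK_X\cdot L^{n-1}}{L^n}\,\cE, \qquad \cJ=c_{\mathrm{triv}}-\cE. \]
The Donaldson-Futaki invariant is at least \(\cM\), and \(\cJ\geq0\) with equality only for trivial test configurations.
One says that \((X,L)\) is uniformly K-stable if \(\cM\geq\delta\cJ\) for some fixed \(\delta>0\).
This holds if \(c_1(L)\) contains a cscK metric and \(\Aut^0(X,L)\) is trivial \cite{BDL20,BHJ19}.

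We will compute \(\cM\) as a derivative with respect to the polarization, an idea used systematically in \cite{BJ23}.

\begin{lem}
\label{lem_derivative}
Let \(\lambda>0\) be rational and set \(L'=L+\lambda K_X\). For small rational \(\eps\geq0\), filter \(H^0(X,\ell(L+\eps L'))\) by
\[ \cF_\eps=\min_i\big(v_i+\ell c_i+\eps\ell(c_i+\lambda A(v_i))\big). \]
Then \(\cE(\cF_\eps)=\cE+\eps(\cE+\lambda\cM)+o(\eps)\).
\end{lem}

\begin{proof}
Adding a constant to all the \(c_i\), we may assume that \(\cL\) is nef and big and that all weights are positive.
Put \(\cL'=\cL+\lambda K^{\log}\). Then
\(\cE(\cF_\eps)=\vol(\cL+\eps\cL')/((n+1)(L+\eps L')^n)\).
By the differentiability of the volume \cite{BFJ09}, the numerator has derivative \((n+1)\cL^n\cdot\cL'\) at \(\eps=0\), and the formula follows.
\end{proof}

We also recall the K-semistability of projective space in valuative form \cite{BJ20}: for any valuation \(\nu\) on \(\bbP^b\), the limit mean \(S(\nu)\) of \(\nu\) on \(\mathcal{O}(1)\) satisfies
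\begin{equation}
\label{eq_Pb}
S(\nu)\leq A(\nu)/(b+1).
\end{equation}

\subsection{A two-orbits fivefold}

Let \(G\) be the variety of planes in \(\bbC^5\) which are isotropic for a skew form of rank four.
It is a smooth hyperplane section of the Grassmannian, with Picard group \(\bbZ H\) and \(-K_G=4H\), and it is a rank one horospherical variety under \(\mathrm{Sp}_4\) \cite{Pas09}.
The planes containing the kernel form a subvariety \(Z\simeq\bbP^3\) of codimension two, whose ideal is generated by sections of \(H\).
The blow-up of \(Z\) is a \(\bbP^2\)-bundle over the three-dimensional quadric, and the exceptional divisor is a \(\bbP^1\)-subbundle.

The space \(H^0(G,\ell H)\) is the sum over \(0\leq i\leq\ell\) of the irreducible representations with highest weights \((\ell-i)\varpi_1+i\varpi_2\).
This is a grading of the homogeneous coordinate ring, and the \(i\)-th summand vanishes to order \(i\) along \(Z\).
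By Weyl's dimension formula, \(i/\ell\) is asymptotically distributed with density \(4y(1-y^2)\) on \([0,1]\), so its mean is \(8/15\).
The inequality \(4\cdot\frac{8}{15}>2\) expresses the K-instability of \(G\), see \cite{Fuj17,HKP21}.

\subsection{Two elementary estimates}

The first one is a form of Izumi's inequality, in the spirit of \cite{BFJ14}.

\begin{lem}
\label{lem_Izumi}
Let \(v\) be a valuation on \(\mathbb{A}^m\times S\), with \(S\) smooth and projective, which is non-negative on the coordinates \(y_1,\ldots,y_m\).
Let \(\nu\) be its restriction to \(S\), let \(q\leq m\), and let \(\omega\) be the Gauss extension of \(\nu\) giving weight \(v(y_j)\) to \(y_j\) for \(j\leq q\) and weight zero to the other coordinates.
Then \(\delta:=A(v)-A(\nu)-\sum_{j\leq q}v(y_j)\) is non-negative, and for \(f\in\bbC(S)[y]\) of degree at most \(d\),
\[ \omega(f)\leq v(f)\leq\omega(f)+(q+1)d\,\delta. \]
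\end{lem}

\begin{proof}
Replace \(S\) by a neighborhood of the generic point of the divisor defining \(\nu\), if there is one.
Then \(\delta\) is the log discrepancy of \(v\) for the reduced normal crossing boundary formed by this divisor and \(y_1\cdots y_q=0\).
Logarithmic forms pull back to logarithmic forms along the divisor defining \(v\), with a determinant of valuation \(\delta\).
By Cramer's rule, a logarithmic vector field thus lowers \(v\) by at most \(\delta\).

Write \(f=\sum_\gamma f_\gamma y_1^{\gamma_1}\cdots y_q^{\gamma_q}\).
A term on which \(\omega\) is minimal is obtained from \(f\) by applying a polynomial of degree at most \(qd\) in the fields \(y_j\partial_j\), \(j\leq q\).
Among the monomials of this \(f_\gamma\) whose coefficient has minimal \(\nu\), choose one of maximal degree, and apply the corresponding product of at most \(d\) fields \(\partial_j\), \(j>q\).
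The result has valuation exactly \(\omega(f)\).
This proves the upper bound, and the lower bound is clear.
\end{proof}

We will use \emph{random divisors} of monomials: in a monomial of degree \(d'\), erase \(d'-d\) of the \(d'\) factors at random.
If the monomial is uniformly distributed, then so is its divisor of degree \(d\), as one checks for \(d'=d+1\).
When \(d\) and \(d'-d\) are large, the normalized exponents of the monomial, of the divisor and of the quotient are close to each other with probability close to one.

The second estimate is a filtered version of Macaulay's bound.
Let \(R=\bigotimes R_j\) be a product of homogeneous coordinate rings of projective varieties of dimensions \(n_j\), with an additional grading \(\wt\).
Let \(\cN\) be a multigraded quotient of \(R\otimes V\), where \(V\) is a finite dimensional space of multidegree zero, also graded by \(\wt\).
Fix \(\alpha\geq0\) and let \(\cF_0\) be the filtration induced on \(\cN\) by \(\alpha\wt\) plus a constant.

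\begin{lem}
\label{lem_Macaulay}
Let \(d\leq d'\) be multidegrees. Let \(\cF\leq\cF_0\) be a filtration of \(\cN_d\), and \(\cF'\) a filtration of \(\cN_{d'}\) such that \(\cF'(fs)\geq\cF(s)+\alpha\wt(f)\) for all homogeneous \(f\in R_{d'-d}\).
Let \(Q\) and \(Q'\) be the total weights of \(\cF_0\) minus those of \(\cF\) and \(\cF'\). Then
\[ Q'\leq(1+o(1))\prod_j(d'_j/d_j)^{n_j}\,Q, \]
where \(o(1)\) tends to zero when all \(d_j\) tend to infinity, independently of \(\cN\) and of the filtrations.
\end{lem}

\begin{proof}
We first claim that the Hilbert function of any multigraded quotient of \(R\otimes V\) grows by at most this factor from \(d\) to \(d'\).
We may treat one \(R_j\) at a time.
By Noether normalization and passing to initial submodules, it is enough to consider the quotient of a polynomial ring in \(n_j+1\) variables by a monomial ideal, with a bounded shift in degree.
Taking random divisors shows that the proportion of monomials outside the ideal does not increase with the degree, whence the claim.

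Now replace \(\cF'\) by \(\min(\cF',\cF_0)\), which still satisfies the hypothesis.
For \(c\geq0\), let \(\cN_d^{c}\subset\gr_{\cF_0}\cN_d\) be spanned by the initial forms of those \(s\) with \(\cF_0(s)-\cF(s)\leq c\), and define \(\cN_{d'}^c\) likewise.
A common orthogonal basis shows that \(Q=\int_0^\infty\operatorname{codim}\cN_d^c\,dc\), and similarly for \(Q'\).
Since \(R_{d'-d}\cN_d^c\subset\cN_{d'}^c\), we conclude by applying the claim to \(\gr_{\cF_0}\cN/R\cN_d^c\).
\end{proof}

\section{Construction of the manifold}
\label{sec_construction}

\subsection{A functional on concave functions}

Let \(\Delta\) be the standard simplex with barycentric coordinates \(x_{pq}\), where \(0\leq p\leq4\) and \(q\in\{0,1\}\), and let \(dx\) be its uniform probability measure.
For \(e\in\bbZ^{10}\), set
\[ e(x)=\sum e_{pq}x_{pq},\qquad \xi(x)=\sum p\,x_{pq},\qquad \chi(x)=\sum q\,x_{pq}. \]
Call a function \(\varphi(\xi,\chi)\) \emph{admissible} if it is the minimum of finitely many affine functions \(\beta_i\xi+\alpha_i\chi+\gamma_i\) with \(0\leq\beta_i\leq\alpha_i\).
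Let \(\osc_\varphi(\xi)\) be the largest difference between slopes \(\alpha_i\) of pieces which realize the minimum somewhere on \(\{\xi\}\times[0,1]\), and set
\[ \Lambda(\varphi)=-\int_\Delta e(x)\,\varphi(\xi(x),\chi(x))\,dx. \]
The following is proved in Section~\ref{sec_example}. We fix such a vector \(e\) from now on.

\begin{prop}
\label{prop_convex}
There exist \(e\in\bbZ^{10}\) with \(\sum e_{pq}=0\), an irrational \(c_0\in\,]1,2[\), and \(C>0\), such that:
\begin{enumerate}
\item \(\Lambda(\varphi)\geq-C\int_\Delta\osc_\varphi(\xi(x))\,dx\) for all admissible \(\varphi\);
\item if \(\varphi\) is admissible with rational coefficients, \(\osc_\varphi=0\) almost everywhere on \([0,4]\), and \(\Lambda(\varphi)\leq0\), then \(\varphi\) is constant on \([0,4]\times[0,1]\);
\item \(\Lambda(\chi+\min(\xi,c_0))=0\).
\end{enumerate}
\end{prop}

\subsection{The factors}

Let \(P\) be the toric \(\bbP^9\)-bundle over \(\bbP^1\) with fiber class \(F\) and fiber coordinates \(T_{pq}\) of class \(H_0-e_{pq}F\).
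Then \(-K_P=10H_0+2F\), and a section of \(sH_0+hF\) is a sum of monomials \(T^{sx}\), \(x\in\Delta\), multiplied by binary forms of degree \(h+se(x)\).

The other factors \(M_j\) are listed below. The integers \(N\) and \(b\) are chosen later, and \(H_j\) denotes the ample generator on \(M_j\).
\[
\begin{array}{c|c|c|c|c|c}
j & M_j & Z_j\subset M_j & S_j & r_j^* & m_j\\ \hline
1 & \bbP^{59} & \text{a hyperplane } \{t=0\} & 1/60 & 1 & 59\\
2 & \bbP^{3539} & \text{linear of codimension } 2389 & 2389/3540 & 59 & 3539\\
3 & G & Z & 8/15 & 295 & 4\\
4 & \bbP^N & & & & N+1\\
5 & \bbP^1\ni[u_0:u_1] & & & & 2\\
6 & \bbP^b\ni[\zeta_0:\cdots:\zeta_b] & & & & 1
\end{array}
\]
For \(j\leq3\), the coordinate ring of \(M_j\) is graded by the order of vanishing along \(Z_j\), and \(S_j\) is the limit mean of this order on \(H_j\).
We let \(I_j\) be the ideal of \(Z_j\).
The numbers are chosen so that
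\begin{equation}
\label{eq_balance}
\sum_{j\leq3}m_jr_j^*S_j=\tfrac12r_1^*+2389r_2^*+2r_3^*=:A^*.
\end{equation}
Indeed the difference is \(\frac{29}{60}-\frac{2389}{60}+\frac{2360}{60}\).
The last term comes from the instability of \(G\), and this is the only purpose of that factor.

Let \(\cA\) be the Cox ring of \(P\times M_1\times\cdots\times M_6\), which is factorial.
Consider non-negative vectors \(w=(w_{pq})\), \(r=(r_1,r_2,r_3)\), \(\tau=(\tau_k)\) with \(\min w=\min\tau=0\).
They define a grading of \(\cA\), hence a valuation \(\omega_{w,r,\tau}\), by giving weight \(w_{pq}\) to \(T_{pq}\), weight \(r_j\) to the order along \(Z_j\), and weight \(\tau_k\) to \(\zeta_k\).
Its log discrepancy is
\(\sum w_{pq}+r_1+2389r_2+2r_3+\sum\tau_k\).
We write \(r(\fa)\) for its value on an ideal \(\fa\) of \(M_1\times M_2\times M_3\).

\subsection{The equations}

Put \(T^2=\prod T_{pq}^2\).
Let \(\fd\) be the ideal on \(P\times M_1\times M_2\) generated by \(I_2\) and by the products of \(T^2t\) with
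\begin{equation}
\label{eq_monomials}
1,\qquad \Big(\frac{T_{p1}}{t\,T_{p0}}\Big)^{\pm1}\ (0\leq p\leq4),\qquad \Big(\frac{T_{p-1,0}T_{p+1,0}}{T_{p0}^2}\Big)^{\pm1}\ (1\leq p\leq3),\qquad \frac{T_{10}}{T_{00}},\qquad \frac{t\,T_{00}}{T_{10}}.
\end{equation}
Choose \(k_0>0\) so large that \(\mathcal{B}=10H_0+(k_0+2)F+H_1+H_2\) is ample and \(\fd\otimes\mathcal{B}^2\) is globally generated, and let \(D\) be a general section of the latter.
The base locus lies in \(P\times M_1\times Z_2\), of dimension \(1219\).
At each of its points, being singular imposes at least \(2389\) conditions on \(D\).
With Bertini's theorem, it follows that \(\{D=0\}\) is smooth.
Let \(Y=\{z^2=D\}\) be the associated double cover of \(P\times M_1\times M_2\).

Next we choose a list \(\fa_0,\ldots,\fa_b\) of ideals on \(M_1\times M_2\times M_3\), with repetitions, such that for some \(\kappa>0\) and all \(r\),
\begin{equation}
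\label{eq_ideals}
\frac1{b+1}\sum_k r(\fa_k)=\tfrac12r_1+2389r_2+2r_3-\kappa\big(|59r_1-r_2|+|5r_2-r_3|\big).
\end{equation}
To do so, take each of \(I_1^{59}+I_2\) and \(I_2^5+I_3\) with frequency \(2\kappa\), for a small rational \(\kappa\).
The point \(\big((\frac12,2389,2)-\kappa(59,6,1)\big)/(1-4\kappa)\) is interior to the box \(\prod_{j\leq3}[0,m_j]\), so it is a rational barycenter of the eight vertices \((i_1,i_2,i_3)\) with positive coefficients.
We complete the list with the ideals \(I_1^{i_1}I_2^{i_2}I_3^{i_3}\) in these proportions.
The unit ideal has positive frequency.
By repeating the list, we arrange that it occurs more than \(\dim(M_1\times\cdots\times M_5)\) times, with \(b=O(N)\).

Each \(\fa_k\) is generated by its sections of degree \((m_1,m_2,m_3)\). Choose a basis \((f_{kj})_j\) of these, homogeneous for the three gradings.
Take general forms \(U_{kj}\) of bidegree \((N+1,2)\) on \(M_4\times M_5\), and set
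\[ \sigma=\sum_{k,j}\zeta_kf_{kj}U_{kj}=\sigma_0u_0^2+\sigma_1u_0u_1+\sigma_2u_1^2,\qquad D'=\sigma_1^2-4\sigma_0\sigma_2. \]
The forms having a singular point with Hessian of rank at most two make up a closed subset of codimension greater than \(N(N-1)/2\).
There are only \(O(N)\) forms \(U_{kj}\).
We fix \(N\) large, so that they are linearly independent and their span \(\cU\) meets this subset only at zero.
Double points of rank at least three are normal and canonical, hence \emph{every non-zero element of \(\cU\) defines an integral hypersurface with canonical singularities}.
Such a hypersurface is crepant over the pair formed by \(\bbP^N\) and half of its discriminant, so this pair is klt.
Log canonical thresholds take finitely many values in a family. There is thus \(\kappa'\in\,]0,1[\) such that all these discriminants have threshold at least \(1/(2-2\kappa')\).

Finally, we define
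\[ X=\{\sigma=0\}\subset Y\times M_3\times M_4\times M_5\times M_6. \]
The coefficients in \(\sigma\) of those \(\zeta_k\) with \(\fa_k=(1)\) have no common zero, so \(X\) is a \(\bbP^{b-1}\)-bundle over \(Y\times M_3\times M_4\times M_5\).
In particular it is smooth.
By the Lefschetz theorem for double covers with smooth ample branch locus, \(H^1(X,\bbR)=0\) and \(F,H_0,\ldots,H_6\) form a basis of \(H^2(X,\bbR)\).
Adjunction gives
\begin{equation}
\label{eq_canonical}
K_X=k_0F-bH_6.
\end{equation}
For the ample classes used below, \(H^0(X,\ell L)\) is a multigraded component of \(\cA[z]/(\sigma,z^2-D)\), by Serre vanishing.
The projection from \(X\) to \(B:=P\times M_1\times\cdots\times M_4\times M_6\) is generically finite, with ramification divisor \(\frac12\operatorname{div}(DD')\). Hence
\begin{equation}
\label{eq_Hurwitz}
A(v)=A(v|_B)-\tfrac12v(D)-\tfrac12v(D').
\end{equation}

\subsection{A cone of valuations}

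Let \(\eta=\max_kr^*(\fa_k)\) and \(\tau_k^*=\eta-r^*(\fa_k)\).
The vector \(\tau^*\) is not constant, and by \eqref{eq_ideals} its mean is \(\bar\tau=\eta-A^*\).
Let \(\Sigma\) be the cone of all \((w,r,\tau)\) of the form
\[ w_{pq}=p\beta+q\alpha,\qquad r=\alpha r^*,\qquad \tau=\alpha\tau^*,\qquad 0\leq\beta\leq\alpha. \]
We denote its points by \((\alpha,\beta)\) and the corresponding valuations of \(\cA\) by \(\omega_{\alpha,\beta}\).
We let \(\wt\) be the grading defined by \(r^*\) and \(\tau^*\) alone.
On \(\Sigma\), the quotients \eqref{eq_monomials} have non-negative weight, and \(T^2t\) has weight \(40\beta+11\alpha\leq59\alpha\). Therefore
\[ \omega_{\alpha,\beta}(D)=2\sum w_{pq}+\alpha,\qquad \omega_{\alpha,\beta}(\sigma)=\alpha\eta. \]

For a valuation \(\nu\) on \(M_6\), let \(\omega_{\alpha,\beta}^\nu\) be defined as \(\omega_{\alpha,\beta}\), but with \(\nu\) in place of \(\tau\) on the last factor.
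We extend these valuations to \(\cA[z]\) by giving \(z\) half the weight of \(D\).
Let \(K\) be the fraction field of the graded ring, for \(\omega^\nu_{\alpha,\beta}\), of the Cox ring of \(B':=P\times M_1\times M_2\times M_3\times M_6\).

\begin{lem}
\label{lem_initial}
The initial form \(\ini\sigma\) is irreducible over \(K\), and \(\ini D\) is not a square modulo \(\ini\sigma\), even in the fraction field.
For \(\omega_{\alpha,\beta}\), the ring \(\cA[z]/(\ini\sigma,z^2-\ini D)\) is a domain.
\end{lem}

\begin{proof}
The form \(\ini\sigma\) is a non-zero element of \(\cU\otimes K\), so it is geometrically irreducible.
The form \(\ini D\) is a general member of one of finitely many linear systems of positive dimension.
It is not a square by Bertini's theorem, and this persists in regular field extensions, such as the one defined by \(\ini\sigma\).
For \(\omega_{\alpha,\beta}\), the coefficients of \(\ini\sigma\) include all \(\zeta_kf_{kj}\) with \(\fa_k=(1)\) and \(\wt f_{kj}=0\).
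These have no common factor, so \(\ini\sigma\) is prime in \(\cA\).
\end{proof}

The quotient filtration induced by \(\omega_{\alpha,\beta}\) is thus a valuation \(v_{\alpha,\beta}\) on \(X\), which restricts to \(\omega_{\alpha,\beta}\) on \(B\).
The discriminant of \(\ini\sigma\) is non-zero, so \(D'\) has weight \(2\alpha\eta\), and \eqref{eq_Hurwitz} yields
\begin{equation}
\label{eq_A}
A(v_{\alpha,\beta})=\alpha\big(A^*+(b+1)\bar\tau-\eta\big)=\alpha b\bar\tau.
\end{equation}

By \eqref{eq_balance}, the weight \(\eta=A^*+\bar\tau\) of \(\sigma\) equals the limit mean of \(\wt\) on the class \(\sum m_jH_j\) of \(\sigma\).
This has the following consequence.
\begin{equation}
\label{eq_mean}
\begin{minipage}{0.85\textwidth}
On the class \(\sum_{j\geq1} s_jH_j\), the limit mean of \(\wt\) is \(\sum_{j\leq3}s_jr_j^*S_j+s_6\bar\tau\), both on the product of the \(M_j\) and on \(\{\sigma=0\}\). The same holds, with \(M_5\) omitted, on the product and on \(\{\sigma_0=0\}\).
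\end{minipage}
\end{equation}
Indeed, let \(V\) be the leading term of the dimension on the product, \(S\) the above linear function, and \(\partial\) the derivative in the direction of the class of the equation.
The total weight on the hypersurface has leading term \(\partial(VS)-\eta V=S\,\partial V\).
Note that \(\sigma_0\) has weight \(\eta\) too, because \(\ini\sigma\) is irreducible.

\section{K-stability without uniform K-stability}
\label{sec_proof}

We consider the classes
\[ L=s_0H_0+hF+\sum_{j=1}^5s_jH_j+b\lambda H_6 \]
whose parameters satisfy, for a small \(\eps_0>0\),
\begin{equation}
\label{eq_region}
1<h,s_1,\ldots,s_4<2,\qquad \lambda>1/\eps_0,\qquad 0<s_5<\eps_0,\qquad 0<s_0<\eps_0s_5/\lambda^2.
\end{equation}
They are Kähler classes, and they form a non-empty open subset of \(H^2(X,\bbR)\).

\begin{thm}
\label{thm_main}
If \(\eps_0\) is small enough, then for all rational \(L\) satisfying \eqref{eq_region}, one has \(\cM>0\) on every non-trivial normal ample test configuration, but \((X,L)\) is not uniformly K-stable.
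\end{thm}

We first deduce the main result from it.

\begin{proof}[Proof of Theorem~\ref{thm_YTD}]
Let \(U\) be the cone over \eqref{eq_region}. Its rational classes are K-stable.
In particular the linear algebraic group \(\Aut^0(X)\) contains no non-trivial torus, since a one-parameter subgroup and its inverse give opposite Donaldson-Futaki invariants.
The set of classes containing an extremal metric is open \cite{LS93}, so if it meets \(U\) it contains a rational class of \(U\).
The extremal vector field of such a metric generates a torus, hence vanishes, and the metric is cscK.
By the Matsushima-Lichnerowicz theorem \(\Aut^0(X)\) is then reductive, hence trivial.
This implies uniform K-stability, a contradiction.
\end{proof}

From now on, \(C\) and \(c\) denote positive constants which depend only on \(X\), and not on \(L\), \(\eps_0\) or the test configuration.
We set
\[ \bar y=\sum_{j\leq3}s_jr_j^*S_j,\qquad y_{\max}=\sum_{j\leq3}s_jr_j^*,\qquad \rho(x)=1+\frac{s_0}{h}e(x),\qquad \vartheta=\frac{\lambda k_0s_0}{h^2}. \]
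By \eqref{eq_canonical}, the class \(L'=L+\lambda K_X\) is obtained from \(L\) by removing \(H_6\) and increasing \(h\) by \(\lambda k_0\).
Among the sections of \(\ell L\), the monomials \(T^{\ell s_0x}\) are asymptotically distributed as \(\rho(x)dx\).
For \(L+\eps L'\), this density becomes
\begin{equation}
\label{eq_density}
\rho_\eps=\rho-\eps\vartheta e+O(\eps^2).
\end{equation}

\subsection{Failure of uniform K-stability}

For rational \(\gamma\) close to \(c_0\), consider the filtration
\(\cF=\min(v_{1,1},\,v_{1,0}+\ell s_0\gamma)\).
Both valuations are diagonal with respect to the decomposition of sections by monomials in \(T\) and \(z\), and on each summand they equal the filtration induced by \(\wt\) plus a constant.
Their joint extended Rees algebra is therefore generated by homogeneous generators of \(\cA\), by \(z\), and by the two deformation parameters.
It follows that a multiple of \(\cF\) is finitely generated and defines a normal ample test configuration. The functionals \(\cM\) and \(\cJ\) are homogeneous, so we ignore the multiple.

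On the summand of \(T^{\ell s_0x}\), the filtration \(\cF\) equals \(\wt+\ell s_0\varphi_\gamma(\xi(x),\chi(x))+O(1)\), where \(\varphi_\gamma=\chi+\min(\xi,\gamma)\).
Apply Lemma~\ref{lem_derivative} on a model where \(v_{1,1}\) and \(v_{1,0}\) occur.
Keeping only these two valuations in \(\cF_\eps\), and using \eqref{eq_A} and \eqref{eq_mean}, we obtain
\[ \cE(\cF_\eps)\leq(1+\eps)\Big(\bar y+b\lambda\bar\tau+s_0\int_\Delta\varphi_\gamma\,\rho_\eps\,dx\Big), \]
with equality for \(\eps=0\).
By \eqref{eq_density}, this gives \(\lambda\cM\leq\vartheta s_0\Lambda(\varphi_\gamma)\), which tends to zero as \(\gamma\to c_0\).
The functional \(\cJ\), which is the maximum minus the mean of the limit distribution of weights, stays bounded away from zero.
Thus \((X,L)\) is not uniformly K-stable.

\subsection{Comparing an arbitrary valuation with the cone}

For a valuation \(v\) on \(X\) with restriction \(\nu\) to \(M_6\), set
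\[ d(v)=A(v)-\frac{b}{b+1}A(\nu). \]
Let \(w_{pq}=v(T_{pq})\), \(r_j=v(I_j)\), \(\tau_k=v(\zeta_k)\), and define
\begin{gather*}
\delta_1=A(\nu)-\sum\tau_k,\qquad \delta_3=A(v|_B)-A(v|_{B'}),\\
\delta_2=A(v|_{B'})-A(\nu)-\Big(\sum w_{pq}+r_1+2389r_2+2r_3\Big).
\end{gather*}
After blowing up the \(Z_j\), each factor is covered by finitely many affine spaces in which the divisors \(\{T_{pq}=0\}\), \(\{\zeta_k=0\}\) and those lying over the \(Z_j\) are coordinate hyperplanes.
In these charts, sections are polynomials of degree bounded linearly in terms of their class.
In particular Lemma~\ref{lem_Izumi} applies, and the \(\delta_j\) are non-negative.

\begin{lem}
\label{lem_margin}
One has \(d(v)\geq0\), and there is a rational point \((\alpha,\beta)\) of \(\Sigma\) such that
\[ \delta_1+\delta_2+\delta_3+\operatorname{dist}\big((w,r,\tau),(\alpha,\beta)\big)+|A(v)-\alpha b\bar\tau|\leq Cd(v). \]
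\end{lem}

\begin{proof}
We bound the two terms subtracted in \eqref{eq_Hurwitz}. Write \(\omega=\omega_{w,r,\tau}\).
The ideal \(\fd\) is monomial in the above charts.
On a toroidal resolution of \(\fd\), which is crepant for the reduced boundary, the mobile part of \(D\) has normal crossings with the boundary by Bertini's theorem.
The sum of the two remains log canonical after taking the product with a model of \(M_6\) and adding the divisor of \(\nu\).
This means that
\(v(D)\leq\omega(\fd)+\delta_2\).

Let \(\fc=\sum_k\zeta_k\fa_k\) be the ideal of coefficients of \(\sigma\) on \(B'\).
Take a smooth model of \(B'\) on which \(\fc\) is principal and \(v|_{B'}\), if non-trivial, is given by a divisor.
There, \(D'\) is the square of a local generator of \(\fc\) times a section which restricts on each fiber \(\bbP^N\) to the discriminant of a non-zero element of \(\cU\).
Inversion of adjunction \cite[Theorem~5.50]{KM98} gives
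\(\frac12v(D')\leq v(\fc)+(1-\kappa')\delta_3\),
and \(v(\fc)=\min_k(\tau_k+r(\fa_k))\).

Inserting both bounds in \eqref{eq_Hurwitz} and using \eqref{eq_ideals}, we find
\(d(v)\geq\frac{\delta_1}{b+1}+\frac{\delta_2}2+\kappa'\delta_3+\Phi\), where
\begin{align*}
\Phi={}&\tfrac12\big(\omega(T^2t)-\omega(\fd)\big)+\kappa\big(|59r_1-r_2|+|5r_2-r_3|\big)\\
&+\Big(\frac1{b+1}\sum_k(\tau_k+r(\fa_k))-\min_k(\tau_k+r(\fa_k))\Big).
\end{align*}
The three terms are non-negative.
The last two vanish exactly when \(r=\alpha r^*\) and \(\tau=\alpha\tau^*\) for some \(\alpha\geq0\).
In that case the first one vanishes exactly when the quotients \eqref{eq_monomials} have non-negative weight, that is, when \(w_{pq}=p\beta+q\alpha\) with \(0\leq\beta\leq\alpha\).
So \(\Phi\) is a non-negative, homogeneous, piecewise linear function of \((w,r,\tau)\) with zero set \(\Sigma\).
It therefore dominates a multiple of the distance to \(\Sigma\).
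The last estimate follows from \(A(v)=d(v)+\frac b{b+1}(\delta_1+\sum\tau_k)\).
\end{proof}

In the next lemma, it is essential that the error in (3) does not grow with \(\lambda\).

\begin{lem}
\label{lem_comparison}
Assume that \(v(u_1)=0\), and let \((\alpha,\beta)\) be as in Lemma~\ref{lem_margin}.
\begin{enumerate}
\item If \(f\in\cA\) has class \(\ell L'\), then \(v(f)\geq\omega_{\alpha,\beta}(f)-C\ell\,d(v)\).
\item If \(s\in H^0(X,\ell L)\), then \(v(s)\leq v_{\alpha,\beta}(s)+C\lambda\ell\,d(v)\).
\item If moreover \(s=u_1^{\ell s_5-1}s'\), with \(s'\in\cA\oplus z\cA\) linear in \((u_0,u_1)\), then
\(v(s)\leq\omega^\nu_{\alpha,\beta}(s')+C\ell\,d(v)\).
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows from \(v(f)\geq\omega_{w,r,\tau}(f)\) and Lemma~\ref{lem_margin}, since only the degrees of \(f\) in \(H_0,\ldots,H_3\) matter.
For a section \(f\) on \(B\), Lemma~\ref{lem_margin} and Lemma~\ref{lem_Izumi}, applied with \(S\) a point and then with \(S=M_6\), give
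\begin{equation}
\label{eq_onB}
|v(f)-\omega_{\alpha,\beta}(f)|\leq Cd(v)\deg f,\qquad |v(f)-\omega_{\alpha,\beta}^\nu(f)|\leq Cd(v)\deg'f.
\end{equation}
Here \(\deg\) is a norm of the class of \(f\), and \(\deg'\) is a norm of that class with \(H_6\) omitted.

We pass from \(B\) to \(X\) by taking norms.
Let \(\omega\) be either of the two valuations.
Let \(f=f_0+zf_1\) have degree \(m\geq1\) in \(u\), and assume that \(\ini f\) is not divisible by \(\ini\sigma\) over \(K\).
Let \(\Nm f\) be the resultant in \(u\) of \(f_0^2-Df_1^2\) and \(\sigma\), which is a section on \(B\).
By Lemma~\ref{lem_initial}, the same expression in the initial forms is non-zero, so
\(\omega(\Nm f)=4\omega(f)+2m\,\omega(\sigma)\).
The Bézout identity for the resultant gives \(u_1^{2m+1}\Nm f=ff^*\) on \(X\), with
\(\omega(f^*)\geq3\omega(f)+2m\,\omega(\sigma)\).
Now \(v(f)=v(\Nm f)-v(f^*)\).
Apply \eqref{eq_onB} to \(\Nm f\), to \(D\), and to the coefficients of \(f^*\) as a polynomial in \(u\) and \(z\).
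We obtain \(v(f)\leq\omega(f)\) up to the corresponding error.
For (2), take for \(f\) a lift of \(s\) of maximal weight.
For (3), take \(f=s'\), whose initial form is linear in \(u\) and hence not divisible by \(\ini\sigma\).
\end{proof}

\subsection{Proof of K-stability}

Fix a normal ample test configuration, with data \((v_i,c_i)\) and filtration \(\cF\).
After a general change of the coordinates \((u_0,u_1)\), which affects nothing above, we have \(v_i(u_1)=0\) for all \(i\).
Let \(d_i=d(v_i)\), and let \((\alpha_i,\beta_i)\) be given by Lemma~\ref{lem_margin}.
With \(C_1\) a rational constant as in Lemma~\ref{lem_comparison}(1), set
\[ \psi_i(x,y)=c_i+s_0\big(\beta_i\xi(x)+\alpha_i\chi(x)\big)+\alpha_iy+\lambda A(v_i)-C_1d_i,\qquad \psi=\min_i\psi_i. \]
Let \(f\in\cA\) have class \(\eps\ell L'\), involve the single monomial \(T^{\eps\ell s_0x}\), and be homogeneous with \(\wt f=\eps\ell y\), so that \(0\leq y\leq y_{\max}\).
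By the choice of \(\psi\), for all \(s\in H^0(X,\ell L)\),
\begin{equation}
\label{eq_product}
\cF_\eps(fs)\geq\cF(s)+\eps\ell\,\psi(x,y).
\end{equation}
We will use this to bound \(\cE(\cF_\eps)\) from below.

For \(x\in\Delta\), write \(\psi(x)=\psi(x,\bar y)\), and let \(i(x)\) be the first index realizing this minimum.
Let \(O(x)\) be the maximum of \(|\alpha_j-\alpha_{i(x)}|\) over the indices \(j\) which realize \(\psi(x,y)\) for some \(y\in[0,y_{\max}]\).
On this interval,
\begin{equation}
\label{eq_linear}
\psi(x,y)\geq\psi(x)+\alpha_{i(x)}(y-\bar y)-y_{\max}O(x).
\end{equation}
In the first three steps, we omit errors which tend to zero as \(\ell\to\infty\).

\subsubsection*{Step 1: slicing}
We pass to an initial filtration, as in \cite{Sze15}.
Filter \(H^0(X,\ell L)\) first by the degree \(m\in[0,\ell s_5]\) in \(u_0\), then by the degree in \(z\), then by a monomial order in \(T\).
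Each graded piece is a multigraded component of the Cox ring of \(\bbP^1\times M_1\times\cdots\times M_4\times M_6\) if \(m\leq1\), and of its quotient by \(\sigma_0\) if \(m\geq2\).
We call the pieces \emph{free} and \emph{thin} accordingly.
They inherit filtrations from \(\cF\), with the same total weight overall.
The \emph{slice} at \(x\) is the sum of the pieces attached to \(T^{\ell s_0x}\).
The proportion of its dimension carried by thin pieces is
\[ \theta'=\frac{s_5\Theta}{2+s_5\Theta},\qquad\text{where}\quad \Theta=\sum_{j=1}^4\frac{m_j\dim M_j}{s_j}+\frac1\lambda. \]

A section \(s\) of degree \(m\) in \(u_0\) has a lift of maximal \(\omega_{\alpha,\beta}\)-weight which is also of degree \(m\).
Indeed, a leading coefficient divisible by \(\sigma_0\) can be removed without lowering the weight, because \(\sigma_0\) and \(\sigma\) have the same weight.
So \(v_{\alpha,\beta}(s)\) is at most the weight of the image of \(s\) in its piece.
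By Lemma~\ref{lem_comparison}(2), for each index \(j\), on every piece of the slice at \(x\),
\begin{equation}
\label{eq_upper}
\cF\leq\alpha_j\wt+\ell\Big(c_j+s_0\big(\beta_j\xi(x)+\alpha_j\chi(x)\big)+C\lambda d_j\Big)+\text{constant},
\end{equation}
where the constant accounts for \(z\) and does not depend on \(\ell\).

Let \(\cF_0\) be the right hand side for \(j=i(x)\).
By \eqref{eq_mean}, the mean of \(\cF_0/\ell\) is the same on free and on thin pieces, namely
\[ E_0(x)=c_i+s_0\big(\beta_i\xi(x)+\alpha_i\chi(x)\big)+\alpha_i(\bar y+b\lambda\bar\tau)+C\lambda d_i,\qquad i=i(x). \]
Lemma~\ref{lem_margin} shows that \(|\psi(x)-E_0(x)|\leq C\lambda d_{i(x)}\).
Write the mean of \(\cF/\ell\) on the slice as
\[ E(x)=E_0(x)-Q(x),\qquad Q=Q_{\mathrm f}+Q_{\mathrm t}, \]
where \(Q_{\mathrm f},Q_{\mathrm t}\geq0\) are the contributions of the free and of the thin pieces.
If \(E_{\mathrm f}(x)\) is the mean of \(\cF/\ell\) on the free pieces alone, then \(Q_{\mathrm f}=(1-\theta')(E_0-E_{\mathrm f})\).
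These quantities depend on \(\ell\), but are bounded independently of it.

\subsubsection*{Step 2: a gap on the free pieces}
We claim that, for \(\eps_0\) small,
\begin{equation}
\label{eq_gap}
\Gamma(x):=\psi(x)-E_0(x)+Q_{\mathrm f}(x)\geq c\lambda\big(d_{i(x)}+O(x)\big).
\end{equation}
The free pieces come from the sections considered in Lemma~\ref{lem_comparison}(3).
By \eqref{eq_Pb}, the mean of \(\nu_j=v_j|_{M_6}\) on \(b\lambda H_6\) is at most \(\lambda(A(v_j)-d_j)\).
Hence, for every index \(j\),
\begin{equation}
\label{eq_one}
E_{\mathrm f}(x)\leq\psi_j(x,\bar y)-(\lambda-C)d_j.
\end{equation}
Next, use \eqref{eq_upper} for two indices \(i\) and \(j\).
On a free piece both bounds are diagonal in the same basis, and their minimum is their half-sum minus half the absolute value of their difference.
Since \(\tau^*\) is not constant, the mean of \(|\wt/\ell-y|\) is at least \(c\lambda\) for any real \(y\). Thus
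\begin{equation}
\label{eq_two}
E_{\mathrm f}(x)\leq\tfrac12(\psi_i+\psi_j)(x,\bar y)+C\lambda(d_i+d_j)-c\lambda|\alpha_i-\alpha_j|.
\end{equation}

Take \(i=i(x)\), and an index \(j\) which attains the maximum defining \(O=O(x)\).
Then \(\psi_j(x,\bar y)\leq\psi(x)+y_{\max}O\).
For \(\Gamma_{\mathrm f}=\psi(x)-E_{\mathrm f}(x)\), inequalities \eqref{eq_one} and \eqref{eq_two} give
\[ \Gamma_{\mathrm f}\geq\tfrac\lambda2d_i,\qquad \Gamma_{\mathrm f}\geq\tfrac\lambda2d_j-y_{\max}O,\qquad \Gamma_{\mathrm f}\geq(c\lambda-y_{\max})O-C\lambda(d_i+d_j). \]
Therefore \((1+4C)\Gamma_{\mathrm f}\geq(c\lambda-(2C+1)y_{\max})O\).
As \(y_{\max}\) is bounded and \(\lambda\) is large, \(\Gamma_{\mathrm f}\geq c\lambda(d_i+O)\) with a new constant.
Finally \(\Gamma=(1-\theta')\Gamma_{\mathrm f}+\theta'(\psi-E_0)\) and \(\theta'\leq C\eps_0\), which proves the claim.

\subsubsection*{Step 3: growth of the slices}
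Slice \(H^0(X,\ell(L+\eps L'))\) in the same way.
To each of its pieces we associate at random a piece of \(H^0(X,\ell L)\), as follows.
The monomial in \(T\) is replaced by a random divisor \(T^{\ell s_0x}\), and the degree in \(z\) is kept.
The degree \(m\) in \(u_0\) is kept if \(m\leq1\).
Otherwise, the monomial in \(u\) is replaced by \(u_0^2\) times a random divisor of its quotient by \(u_0^2\).
Uniform distributions are preserved, and with probability tending to one the normalized exponents of the monomial in \(T\) and of its quotient are close to \(x\).

The two pieces are components of one module over the Cox ring of \(\bbP^1\times M_1\times\cdots\times M_4\).
By \eqref{eq_product} and \eqref{eq_linear}, Lemma~\ref{lem_Macaulay} applies with \(\alpha=\alpha_{i(x)}\), with the filtration \(\cF_0\) of Step~1, and with
\[ \cF'=\cF_\eps-\eps\ell\big(\psi(x)-\alpha_{i(x)}\bar y-y_{\max}O(x)\big). \]
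On the new pieces, the mean of \(\cF_0/\ell\) is \(E_0(x)+\eps\alpha_{i(x)}\bar y\), by \eqref{eq_mean}.
The growth factor in Lemma~\ref{lem_Macaulay} is exactly that of the dimension of a free piece.
The number of thin pieces is multiplied by \(1+\eps\).
The formula for \(\Theta\) shows that the dimension of a slice grows by the factor of a free piece times \(1+\eps\theta\), where
\[ \theta=\frac{s_5}{\lambda(2+s_5\Theta)}. \]
Altogether, denoting by \(\langle\cdot\rangle\) the uniform average over the monomials \(T^{\ell s_0x}\),
\[ \cE(\cF_\eps)\geq\Big\langle\rho_\eps\Big(E_0+\eps(\psi-y_{\max}O)-\frac{Q_{\mathrm f}+(1+\eps)Q_{\mathrm t}}{1+\eps\theta}\Big)\Big\rangle. \]
We have \(\cE=\langle\rho E\rangle\) and \(E=\psi-\Gamma-Q_{\mathrm t}\).
Expanding in \(\eps\) with \eqref{eq_density}, we find that, up to an error bounded by a multiple of \(\eps\),
\[ \frac{\cE(\cF_\eps)-\cE}\eps-\cE\geq\big\langle\rho(\Gamma-y_{\max}O+\theta Q)+\vartheta e(\Gamma+Q_{\mathrm t})-\vartheta e\psi\big\rangle. \]

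For \(\eps_0\) small, \eqref{eq_region} ensures that \(\frac12\leq\rho\leq2\) and \(\vartheta|e|\leq\theta/4\leq1/4\).
By \eqref{eq_gap}, the right hand side is then at least
\(\langle c\lambda(d_{i(x)}+O)+\frac\theta8\rho Q-\vartheta e\psi\rangle\), with a new constant \(c\).
Let \(\ell\to\infty\) and then \(\eps\to0\). Lemma~\ref{lem_derivative} yields
\begin{equation}
\label{eq_final}
\lambda\cM\geq c\lambda\int_\Delta\big(d_{i(x)}+O(x)\big)dx+\frac\theta8\Big(\int_\Delta\rho E_0\,dx-\cE\Big)-\vartheta\int_\Delta e\psi\,dx.
\end{equation}
The middle term is non-negative, being the limit of \(\frac\theta8\langle\rho Q\rangle\).

\subsubsection*{Step 4: conclusion}
By definition, \(\psi(x)=s_0\varphi(\xi(x),\chi(x))\) for an admissible function \(\varphi\) with slopes \((\beta_i,\alpha_i)\) and \emph{rational} coefficients.
The last term of \eqref{eq_final} is \(\vartheta s_0\Lambda(\varphi)\).
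Moving \(\chi\) within \([0,1]\) amounts to moving \(y\) by at most \(s_0\), which is less than both \(\bar y\) and \(y_{\max}-\bar y\).
Hence \(\osc_\varphi(\xi(x))\leq2O(x)\).
By Proposition~\ref{prop_convex}(1), if \(\eps_0\) is small, the last term is at least minus half of the first one. This proves \(\cM\geq0\).

Assume that \(\cM=0\).
Then \(d_{i(x)}=O(x)=0\) almost everywhere.
It follows that \(\Lambda(\varphi)\geq0\), hence that the last two terms of \eqref{eq_final} vanish as well.
By Proposition~\ref{prop_convex}(2), \(\varphi\) is constant, so \(\alpha_{i(x)}=0\) almost everywhere.
Lemma~\ref{lem_margin} gives \(A(v_{i(x)})=0\), so \(v_{i(x)}\) is the trivial valuation and \(E_0=c_{\mathrm{triv}}\) almost everywhere.
The vanishing of the middle term now reads \(\cJ=0\), and the test configuration is trivial.
This completes the proof of Theorem~\ref{thm_main}. \qed

\section{An example in convex geometry}
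\label{sec_example}

It remains to prove Proposition~\ref{prop_convex}.
It is enough to find a rational vector \(e\), which we look for in the form \(e_{pq}=e_p+(2q-1)f_p\) with \(\sum e_p=0\).

Let \(x_p=x_{p0}+x_{p1}\).
Given the \(x_p\), the differences \(x_{p1}-x_{p0}\) are independent and uniform on \([-x_p,x_p]\), and their half-sum is \(\chi-\frac12\).
Let \(\pi\) be the density of \(\xi\), and let \(\pi_p\) and \(\pi'_p\) be the densities of the images under \(\xi\) of \(x_p\,dx\) and \(x_p^2\,dx\).
By the Curry-Schoenberg theorem \cite{CS66}, these are multiples of B-splines, of degrees \(8\), \(9\) and \(10\).
Their knots are \(0,\ldots,4\), all double, except that \(p\) is triple for \(\pi_p\) and quadruple for \(\pi_p'\).
They have rational coefficients.
Their orders of smoothness at the knots show that the \(\pi_p\) are linearly independent, and so are the \(\pi_p'\).
The function \(\pi\) vanishes to order exactly \(7\) at \(0\) and \(4\).
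Set
\[ g(y)=\int_\Delta e(x)\max(\xi(x)-y,0)\,dx,\qquad n=-\frac16\sum f_p\pi_p'. \]
Then \(g''=\sum e_p\pi_p\), the derivative \(g'\) is supported in \([0,4]\), and \(|n|\leq C\pi\). For functions \(\phi\) and \(a\) of \(\xi\),
\begin{equation}
\label{eq_Lambda}
\Lambda\big(\phi+(\chi-\tfrac12)a\big)=\int_0^4(\phi'g'+an).
\end{equation}

\subsection{Choice of the parameters}

Consider the four-dimensional space of those \((f_p)\) with \(\int n=0\), and the map sending \((f_p)\) to the polynomial \(y\mapsto\int_0^yn\) on \(]1,2[\).
A non-zero compactly supported spline of degree \(10\) needs at least \(12\) knots, and with exactly \(12\) given knots it is unique up to scalar.
So if \(n\) vanishes on \(]1,2[\), it vanishes on \([0,1]\) and is determined up to scalar on \([2,4]\).
The map thus has rank at least three.
It follows that for \((c_0,c_1)\) outside a proper algebraic subset of \(]1,2[^2\), the three linear forms
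\[ \int_0^{c_0}n,\qquad \int_0^{c_1}n,\qquad \int_0^4n \]
in \((f_p)\) are independent.
Pairs of conjugate irrational elements of \(\bbQ(\sqrt2)\) are dense in \(\bbR^2\), and we fix such a pair \(c_0<c_1\) with this property.

The three equations
\[ g'(c_0)=0,\qquad g'(c_1)=0,\qquad g(c_0)=g(c_1) \]
form a Galois invariant linear system on the four-dimensional space of \((e_p)\).
Choose a non-zero rational solution.
The number \(\gamma=g(0)-g(c_0)\) is rational, so we can then choose rational \(f_p\) such that
\begin{equation}
\label{eq_n}
\int_0^{c_0}n=\int_0^{c_1}n=\int_0^4n=\gamma.
\end{equation}
By \eqref{eq_Lambda}, \(\Lambda(\chi+\min(\xi,c_0))=g(c_0)-g(0)+\gamma=0\), which is item (3).

The function \(g'\) is a non-zero combination of the four B-splines of degree \(10\) with triple knots at \(0,\ldots,4\).
Their supports are \([0,3]\), \([0,4]\), \([0,4]\) and \([1,4]\).
By Rolle's theorem, \(g'\) has three distinct zeros in \(]1,2[\).
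The Schoenberg-Whitney theorem, in its version with multiplicities \cite{dB76}, says that interpolation by consecutive B-splines at ordered points is uniquely solvable as soon as the \(j\)-th point is interior to the support of the \(j\)-th B-spline.
Hence the three zeros are simple, there is no other zero in \(]0,4[\), and the coefficients of the first and last B-splines are non-zero.
In particular \(g'\) vanishes to order exactly \(8\) at \(0\) and \(4\).
Replacing \(e\) by \(-e\) if needed, we have \(g'<0\) on \(]0,c_0[\), \(g>g(c_0)\) on \(]c_0,c_1[\), and \(g'>0\) on \(]c_1,4[\).

\subsection{The inequality}

For a small \(\delta>0\), define
\[ H(y)=\begin{cases}-\delta\,g'(y)\,y(c_0-y)&\text{on }[0,c_0],\\ g(y)-g(c_0)&\text{on }[c_0,c_1],\\ \delta\,g'(y)(y-c_1)(4-y)&\text{on }[c_1,4].\end{cases} \]
This function is \(C^1\).
It vanishes to order \(9\) at \(0\) and \(4\), to order \(2\) on each side of \(c_0\) and \(c_1\), and is positive elsewhere.
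On the two outer intervals \(|H'|\leq C\delta|g'|\).
So \(\mu:=g'-H'\) is negative on \(]0,c_0[\), zero on \([c_0,c_1]\), and positive on \(]c_1,4[\).
Set
\[ W(y)=\int_0^y\big(n+\mu\mathbf{1}_{[0,c_0]}\big). \]
Since \(\int_0^{c_0}\mu=-\gamma\), equation \eqref{eq_n} shows that \(W\) vanishes at \(c_0\), \(c_1\) and \(4\).
It is Lipschitz, and vanishes to order at least \(8\) at \(0\) and \(4\).
Comparing orders of vanishing gives \(W^2\leq CH\pi\).

Let \(\varphi\) be a smooth concave function with \(0\leq\partial_\xi\varphi\leq\partial_\chi\varphi\). Put
\[ \phi=\int_0^1\varphi\,d\chi,\qquad a=\int_0^1\partial_\chi\varphi\,d\chi,\qquad \osc_\varphi=-\int_0^1\partial_\chi^2\varphi\,d\chi. \]
Then \(0\leq\phi'\leq a\), and \(|\varphi-\phi-(\chi-\frac12)a|\leq\osc_\varphi\) for \(\chi\in[0,1]\).
By concavity and the Cauchy-Schwarz inequality, \((a')^2\leq-\phi''\osc_\varphi\).
Integrating by parts,
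\begin{equation}
\label{eq_parts}
\int_0^4(\phi'g'+an)=-\int_0^4H\phi''+\int_0^{c_0}(a-\phi')|\mu|+\int_{c_1}^4\phi'\mu-\int_0^4a'W.
\end{equation}
The first three terms are non-negative, and
\[ |a'W|\leq-H\phi''+\frac{W^2}{4H}\osc_\varphi\leq-H\phi''+C\pi\osc_\varphi. \]
With \eqref{eq_Lambda}, this gives \(\Lambda(\varphi)\geq-C\int\pi\osc_\varphi\).
Item (1) follows by mollifying an admissible function.

Finally, let \(\varphi\) be as in item (2).
On \([0,4]\times[0,1]\) it equals \(\phi(\xi)+(\chi-\frac12)a\), where \(a\) is constant and \(\phi\) is concave and piecewise linear with rational breakpoints.
Formula \eqref{eq_parts} still holds, with \(\phi''\) a measure and without its last term.
If \(\Lambda(\varphi)\leq0\), the three remaining terms vanish.
The first one forces the breakpoints of \(\phi\) to lie in \(\{c_0,c_1\}\).
These numbers are irrational, so \(\phi\) is affine.
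The other two terms give \(\phi'=a\) and \(\phi'=0\), hence \(\varphi\) is constant. \qed

\end{document}
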